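\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem*{unThm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{unCor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Not}[Thm]{Notation}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\out}{\operatorname{out}}

\title{The zone of a line in an arrangement of circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The zone of a line in an arrangement of $n$ lines has complexity $O(n)$. We show that this theorem fails for circles. We construct $n$ circles, all arbitrarily close to the unit circle, for which the zone of a line has complexity at least $n\alpha(n)-O(n)$, where $\alpha$ is the inverse Ackermann function. We also prove the matching upper bound $O(n\alpha(n))$ when the ratios of the radii are bounded. The examples come from a recursive construction with parabolas over a non-Archimedean real closed field. They also show that the zone theorem for hyperplanes fails for spheres in every dimension $d\geq 2$.
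\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A finite family of curves divides the plane into faces. The \emph{zone} of a line $L$ is the set of faces that $L$ meets, and its \emph{complexity} is the total number of edges of these faces. The zone theorem \cite{CGL,EOS} states that the complexity is $O(n)$ if the family consists of $n$ lines. It is one of the basic tools of discrete and computational geometry. For instance, it shows that inserting $n$ lines one at a time constructs their arrangement in time $O(n^2)$.

For $n$ circles, Edelsbrunner, Guibas, Pach, Pollack, Seidel and Sharir \cite{EGPPSS} proved the upper bound $O(n2^{\alpha(n)})$, where $\alpha$ is the inverse Ackermann function. Their proof uses only the number of crossings between two curves. It leaves open whether the zone theorem itself holds for circles, and as far as we know the best lower bound has remained linear. We show that the theorem does not hold.

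\begin{unThm}[{Theorem \ref{Thm: circles}}]
For every $n$ there is a family of $n$ circles in which the zone of a line has complexity at least $(\alpha(n)-7)n$. The circles can be chosen arbitrarily close to the unit circle.
\end{unThm}

For circles of comparable sizes, this order of growth is optimal.

\begin{unThm}[{Theorem \ref{Thm: tight}}]
Fix $\rho>1$. The maximal complexity of the zone of a line in a family of $n$ circles with radii in $[1,\rho]$ is $\Theta(n\alpha(n))$.
\end{unThm}

We first recall what is known about zones of curves, and then describe the proofs of the two bounds.

\subsection{Zones and Davenport--Schinzel sequences}

The method of \cite{EGPPSS} records the curves met along the boundary of the zone. The resulting word has no long alternation between two letters, so it is a Davenport--Schinzel sequence. Hart and Sharir \cite{HS} discovered that such sequences can have length $\Theta(n\alpha(n))$. Wiernik and Sharir \cite{WS} realized this length as the lower envelope of $n$ segments, and Shor gave a simpler realization, see \cite{SA}.

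These realizations place the endpoints of the segments freely. In a zone, the role of the endpoints is played by the crossings with one given curve, which is a serious restriction. Consider the zone of a circle in an arrangement of lines. It has complexity $O(n\alpha(n))$ \cite{EGPPSS,BEPY}, and this bound is attained by pseudolines. However, Nivasch \cite{Niv} proves that straight lines cannot produce the large Hart--Sharir sequences in such a zone, and he conjectures a linear bound for them. Our result shows that arrangements of circles have enough freedom to produce superlinear zones.

\subsection{The lower bound}

To first order, circles close to the unit circle behave as graphs of quadratic polynomials, and a ray from the origin corresponds to a vertical line. We therefore work with such graphs, which we call \emph{parabolas}. For them we also obtain the exact order of growth.

\begin{unCor}[{Corollary \ref{Cor: parabolas}}]
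The maximal complexity of the zone of a vertical line in a family of $n$ parabolas is $\Theta(n\alpha(n))$.
\end{unCor}

The scheme of our double induction, in which curves are grouped into fans and copies of one configuration are substituted for the fans of another, is that of \cite{HS,WS} and of Shor's construction. The new ingredient is the statement carried through the induction. We prescribe the initial slopes in each fan arbitrarily and to any precision, and we make the gaps between fans very wide. The curves have no endpoints. When a curve has served its purpose, its concavity takes it out of the way, and the wide gaps prevent it from closing the faces below too early. The inductive step uses two very different scales. We separate them by passing to a non-Archimedean real closed field, and we return to $\Rr$ by the transfer principle.

In $\Rr^d$, the zone of a hyperplane in an arrangement of $n$ hyperplanes has complexity $O(n^{d-1})$ \cite{ESS}. Our examples show that this does not extend to spheres.

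\begin{unCor}[{Corollary \ref{Cor: spheres}}]
For every $d\geq 2$, the cells met by a hyperplane in an arrangement of $n$ spheres in $\Rr^d$ can have $\Omega(n^{d-1}\alpha(n))$ vertices.
\end{unCor}

\subsection{The upper bound and an open question}

The factor $2^{\alpha(n)}$ in \cite{EGPPSS} comes from alternations of length five. It is known that one order of alternation can be saved for semi-infinite curves \cite{AD}. We obtain the same saving for circles of comparable radii, by cutting them along parallel lines and sorting the arcs into boundedly many classes.

We do not determine the exact order for arbitrary radii. In that case the maximal complexity lies between $\Omega(n\alpha(n))$ and $O(n2^{\alpha(n)})$, and it remains open whether the lower bound is sharp.

\subsection{Organization}

Section \ref{Section: preliminaries} fixes the notation and states the known results that we use. Section \ref{Section: arrays} contains the recursive construction with parabolas. Section \ref{Section: lower} deduces the lower bounds for parabolas, circles and spheres. Section \ref{Section: upper} proves the upper bounds.

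\section{Arrangements and real closed fields}\label{Section: preliminaries}

This section defines the complexity of a zone and states the three results on which the proofs depend: the Hart--Sharir bound, the combination lemma and the transfer principle.

\subsection{Arrangements and zones}

Our curves are circles, parabolas or arcs of these. A finite family $\cC$ of curves is in \emph{general position} if all intersections are transversal crossings away from the endpoints, and no three curves have a common point. When we consider a line $L$, we require this of $\cC\cup\{L\}$. All statements about planar zones refer to families in general position.

\begin{Def}
The \emph{vertices} of $\cC$ are the crossing points. The \emph{edges} are the components of the curves minus the vertices, and the \emph{faces} are the components of the complement of the curves. Each edge has two sides, and the \emph{complexity} of a face is the number of sides of edges adjacent to it. Denote by $z(L,\cC)$ the sum of the complexities of the faces that meet $L$. For a family $\cA$ of compact arcs, denote by $\out(\cA)$ the complexity of its unbounded face.
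\end{Def}

We need the following case of the combination lemma.

\begin{Thm}[{\cite{GSS}, see also \cite{HP}}]\label{Thm: combination}
There is a constant $c$ with the following property. Let $\cA$ and $\cB$ be disjoint finite families of circular arcs whose union is in general position. Then
\[
\out(\cA\cup\cB)\leq c\,\big(\out(\cA)+\out(\cB)\big).
\]
\end{Thm}

\subsection{Davenport--Schinzel sequences}

Write $f^{\circ m}$ for the $m$-th iterate of a function $f$. The Ackermann functions and the inverse Ackermann function are defined by
\[
A_1(m)=2m,\qquad A_{k+1}(m)=A_k^{\circ m}(1),\qquad \alpha(n)=\min\{k\mid A_k(k)\geq n\}.
\]
Thus $A_2(m)=2^m$, and $A_k(m)$ is nondecreasing in $k$ and $m$. The function $\alpha$ tends to infinity, and $\alpha(Cn)=\alpha(n)+O(1)$ for every fixed $C\geq1$.

\begin{Def}
A \emph{Davenport--Schinzel sequence of order $3$} is a word in which adjacent letters are distinct and which has no subsequence $ababa$ with $a\neq b$. The maximal length of such a word on $n$ letters is $\lambda_3(n)$.
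\end{Def}

\begin{Thm}[{\cite{HS}}]\label{Thm: HS}
We have $\lambda_3(n)=\Theta(n\alpha(n))$.
\end{Thm}

\subsection{Real closed fields}

Fix a non-Archimedean real closed field $\Ff$ containing $\Rr$, for example the field of real Puiseux series. An element of $\Ff$ is \emph{finite} if its absolute value is less than some real number, and \emph{infinite} otherwise. It is \emph{infinitesimal} if its absolute value is less than every positive real number. A strict inequality between real numbers remains true after infinitesimals are added to both sides.

\begin{Thm}[Transfer principle {\cite[Proposition 5.2.3]{BCR}}]\label{Thm: transfer}
The fields $\Rr$ and $\Ff$ satisfy the same first-order sentences of the language of ordered fields with real parameters.
\end{Thm}

\section{Arrays of parabolas}\label{Section: arrays}

In this section we construct families of parabolas in which a typical member reaches the top of many initial subfamilies. We then estimate the size of these families.

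\subsection{Arrays and witnesses}

The two definitions below make sense over $\Rr$ and over $\Ff$. Let $v=(v_1,\ldots,v_m)$ with $v_1>\cdots>v_m$, and let $M\geq1$.

\begin{Def}\label{Def: array}
A \emph{$(v,M)$-array} with $N$ rows consists of numbers $a_1,\ldots,a_N$ and polynomials
\[
f_{ij}(t)=a_i+b_{ij}t+c_{ij}t^2\qquad(1\leq i\leq N,\ 1\leq j\leq m)
\]
such that
\[
a_{i+1}-a_i>M,\qquad |b_{ij}-v_j|<\frac1M,\qquad -\frac1M<c_{ij}\leq0.
\]
We allow $m=0$, in which case the array consists only of the numbers $a_i$.
\end{Def}

Each row is a fan of $m$ parabolas through the point $(0,a_i)$.

\begin{Def}\label{Def: witness}
A \emph{witness} of the array is a triple $(i,j,r)$, with $1\leq i<r\leq N$ and $1\leq j\leq m$, for which there is a \emph{time} $t>M$ such that:
\begin{enumerate}
\item[(W1)] $f_{ij}(t)>f_{i'j'}(t)+M$ for every $(i',j')\neq(i,j)$ with $i'\leq r$;
\item[(W2)] $a_{r+1}-a_r>4t^2+M$ if $r<N$;
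\item[(W3)] $f_{ij}(t)>a_r+(v_m-1/M)\,t$.
\end{enumerate}
\end{Def}

\begin{Rem}
Condition (W1) says that $f_{ij}$ is on top of the first $r$ rows at time $t$. Condition (W2) will ensure that the face above these rows stays open until time $t$. Condition (W3) and the margins $M$ are used only in the induction.
\end{Rem}

\begin{Not}
For integers $k,m\geq0$, define $N(0,m)=1$, $N(k,0)=2^k$ and
\[
N(k,m)=N(k,m-1)\cdot N\big(k-1,N(k,m-1)\big)\qquad(k,m\geq1).
\]
Then $N(k,m)\geq2^k$. Set also $w_k=k-1+2^{-k}$, so that $w_0=0$ and
\[
w_k=w_{k-1}+1-2^{-k}.
\]
\end{Not}

\subsection{Construction over a non-Archimedean field}

The main step of the lower bound is the following theorem. It is essential that the number of rows does not depend on $v$ or $M$.

\begin{Thm}\label{Thm: arrays}
Let $k,m\geq0$. For all real $v_1>\cdots>v_m$ and $M\geq1$, there is a real $(v,M)$-array with $N(k,m)$ rows and at least $w_k\,m\,N(k,m)$ witnesses.
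\end{Thm}

\begin{proof}
We use induction on $k$ and, for fixed $k$, on $m$. If $k=0$, take the single row $f_{1j}(t)=v_jt$. If $m=0$, take $a_i=2Mi$. Now let $k,m\geq1$, fix $v$ and $M$, and put
\[
N=N(k,m-1),\qquad N'=N(k-1,N).
\]

\smallskip\noindent\emph{Step 1: the inner array.}
Choose a real $M'\geq M$, with $(v_{m-1}-v_m)M'\geq M+1$ if $m\geq2$. By induction, there is a real $((v_1,\ldots,v_{m-1}),M')$-array $(a_i,f_{ij})$ with $N$ rows and at least $w_k(m-1)N$ witnesses. Fix a time for each witness. If $(i,j,r)$ is a witness with time $t$, then $t>M'$ and $v_{m-1}-1/M'\geq v_m+M/M'$. Hence (W3) gives
\begin{equation}\label{Eq: above}
f_{ij}(t)>a_r+v_mt+M.
\end{equation}
The conditions at the chosen times are finitely many strict inequalities. They persist, as do the conditions of Definition \ref{Def: array}, if we subtract $\delta t^2$ from every $f_{ij}$ for a small real $\delta>0$. We may thus assume that
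\begin{equation}\label{Eq: concave}
c_{ij}<0\qquad\text{for all }i\leq N\text{ and }j<m.
\end{equation}

\smallskip\noindent\emph{Step 2: one more line in each row.}
For a real $\eta\in(0,1)$, define $u_1>\cdots>u_N$ by
\[
u_N=v_m,\qquad u_i=u_{i+1}+\eta^{N-i},
\]
and put $\ell_i(t)=a_i+u_it$. Let $D=a_N-a_1+M+1$ and $t_i=D\eta^{i-N}$ for $i<N$. We claim that the following properties hold for small $\eta$.
\begin{enumerate}
\item[(a)] $|u_i-v_m|<1/M$ for all $i$, and $t_i>M$ for $i<N$.
\item[(b)] If $(i,j,r)$ is a witness of the inner array with time $t$, then $f_{ij}(t)>\ell_{i'}(t)+M$ for all $i'\leq r$.
\item[(c)] If $i<N$, then $\ell_i(t_i)>\ell_{i'}(t_i)+M$ for all $i'\neq i$.
\item[(d)] If $i<N$, then $\ell_i(t_i)>f_{i'j}(t_i)+M$ for all $i'\leq N$ and $j<m$.
\end{enumerate}
As $\eta\to0$, we have $u_i\to v_m$ and $t_i\to\infty$. This gives (a), and it gives (b) by \eqref{Eq: above}. For (c), if $i'>i$, then
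\[
\ell_i(t_i)-\ell_{i'}(t_i)\geq a_1-a_N+\eta^{N-i}t_i=M+1.
\]
If $i'<i$, then $u_{i'}-u_i\leq N\eta^{N-i+1}$, so
\[
\ell_i(t_i)-\ell_{i'}(t_i)\geq a_i-a_{i-1}-ND\eta,
\]
which exceeds $M$ for small $\eta$. For (d), we have $\ell_i(t_i)-v_mt_i\geq a_1$, whereas $f_{i'j}(t_i)-v_mt_i\to-\infty$ by \eqref{Eq: concave}. This proves the claim. Fix such an $\eta$.

\smallskip\noindent\emph{Step 3: the outer array.}
The theorem for the pair $(k-1,N)$ is a first-order sentence, and it holds in $\Rr$ by induction. By Theorem \ref{Thm: transfer}, it holds in $\Ff$. Let $K\in\Ff$ be positive and infinite. We obtain a $((u_1,\ldots,u_N),K)$-array over $\Ff$ with $N'$ rows and at least $w_{k-1}NN'$ witnesses. Denote its polynomials by $g_{Ii}$, where $I\leq N'$ and $i\leq N$, and its constant terms by $B_I=g_{Ii}(0)$.

We combine the two arrays. The new rows are the pairs $(I,i)$ in lexicographic order. The row $(I,i)$ has constant term $B_I+a_i$ and consists of the polynomials
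\[
h_{(I,i),j}=B_I+f_{ij}\quad(j<m),\qquad h_{(I,i),m}=a_i+g_{Ii}.
\]
We call the set of rows with first index $I$ the \emph{block} $I$. The gaps between constant terms exceed $M$ inside a block, and they are positive and infinite between consecutive blocks. The slope of $g_{Ii}$ at $0$ differs from $u_i$ by an infinitesimal, and its quadratic coefficient is a nonpositive infinitesimal. By (a), we have a $(v,M)$-array over $\Ff$ with $NN'=N(k,m)$ rows. Moreover, for every real $t$:
\begin{enumerate}
\item[(e)] $h_{(I,i),m}(t)-B_I-\ell_i(t)$ is infinitesimal;
\item[(f)] $h_{(I',i),j}(t)-B_I$ is negative and infinite for all $I'<I$ and all $i,j$.
\end{enumerate}

\smallskip\noindent\emph{Step 4: the witnesses.}
We exhibit three kinds of witnesses of the combined array.

First, let $(i,j,r)$ be a witness of the inner array with time $t$. For every $I$, the triple $((I,i),j,(I,r))$ is a witness with the same real time. Indeed, (W1) holds against the first $m-1$ columns of the block $I$ by assumption, against its last column by (b) and (e), and against the lower blocks by (f). Condition (W2) is inherited if $r<N$. If $r=N$, the next gap is infinite or there is no next row. Condition (W3) follows from \eqref{Eq: above}.

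Second, for every $I$ and every $i<N$, the triple $((I,i),m,(I,N))$ is a witness with the real time $t_i$. Here (W1) follows from (c), (d), (e) and (f). The next gap is again infinite or absent, which gives (W2). Condition (W3) follows from (e) and from (c) with $i'=N$, because $\ell_N(t)=a_N+v_mt$.

Third, let $(I,i,R)$ be a witness of the outer array with time $t>K$. We show that $((I,i),m,(R,N))$ is a witness with time $t$. Passing from the outer array to the last column of the combined array changes the polynomials and the gap after the block $R$ by finite amounts. The margin $K$ is infinite, so (W2) holds, and (W1) holds against the last column. Since $u_N=v_m$, condition (W3) for the outer array gives
\begin{equation}\label{Eq: outer}
h_{(I,i),m}(t)>B_R+a_i+(v_m-1/K)\,t.
\end{equation}
As $(1/M-1/K)t$ is positive and infinite, this implies (W3) for the combined array. Finally, let $I'\leq R$, $i'\leq N$ and $j<m$. By \eqref{Eq: outer},
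\[
h_{(I,i),m}(t)-h_{(I',i'),j}(t)>-c_{i'j}t^2+(v_m-1/K-b_{i'j})\,t+a_i-a_{i'}.
\]
On the right, the leading coefficient is a positive real number by \eqref{Eq: concave}, the other coefficients are finite, and $t$ is infinite. The right side is therefore positive and infinite. This completes the proof of (W1).

The witnesses of the first kind have $j<m$. Those of the second kind involve a single block, and those of the third kind have $I<R$. Thus all these witnesses are distinct. Since $N\geq2^k$, their number is at least
\begin{align*}
w_k(m-1)NN'+(N-1)N'+w_{k-1}NN'
&\geq NN'\big(w_k(m-1)+1-2^{-k}+w_{k-1}\big)\\
&=w_k\,m\,N(k,m).
\end{align*}

The existence of a $(v,M)$-array with $N(k,m)$ rows and this many witnesses is a first-order sentence with the real parameters $v$ and $M$. It holds in $\Ff$, so it holds in $\Rr$ by Theorem \ref{Thm: transfer}.
\end{proof}

\subsection{The size of the arrays}

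We apply Theorem \ref{Thm: arrays} with one column, so we need to bound $N(k,1)$.

\begin{Lem}\label{Lem: size}
For $k\geq2$ we have $N(k,1)\leq A_{k+1}(6)$.
\end{Lem}

\begin{proof}
Put $P_k(m)=mN(k,m)$ for $m\geq1$. The recursion for $N$ reads
\[
N(k,m)=P_{k-1}^{\circ m}(2^k).
\]
Hence $P_0(m)=m$, $P_1(m)=2m$ and $P_2(m)=m2^{m+2}$. By induction, for $k\geq2$ the function $P_k$ is increasing and $N(k,m)\geq2^{m+k}$. In particular $P_k(m)\geq m^2$ and $P_k(1)\geq2^{k+1}$. For $k\geq3$, it follows that
\[
P_k(m)\leq N(k,m)^2\leq P_{k-1}^{\circ(m+1)}(2^k)\leq P_{k-1}^{\circ(m+2)}(1).
\]
We prove that $P_k(m)+5\leq A_{k+1}(m+5)$ for $k\geq2$. For $k=2$, we have $m2^{m+2}+5\leq2^{2(m+4)}\leq A_3(m+5)$. For $k\geq3$, iterating the inequality for $k-1$ and using $6\leq A_k(4)=A_k^{\circ3}(1)$ gives
\[
P_k(m)+5\leq A_k^{\circ(m+2)}(6)\leq A_k^{\circ(m+5)}(1)=A_{k+1}(m+5).
\]
The lemma is the case $m=1$.
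\end{proof}

We now have at most $A_{k+1}(6)$ parabolas with at least $k-1$ witnesses each on average. The next section turns these witnesses into edges of a zone.

\section{Zones of superlinear complexity}\label{Section: lower}

This section proves the lower bounds. We first express what a witness provides in terms of the order of the curves alone, so that it carries over from parabolas to circles.

\subsection{Parabolas}

\begin{Def}\label{Def: visible}
Let $\varphi_1,\ldots,\varphi_n$ be continuous real functions on an interval $[0,T)$, where $T\leq\infty$, with $\varphi_1(0)<\cdots<\varphi_n(0)$. A pair $(i,r)$ with $i\leq r$ is \emph{visible} if there is $t\in(0,T)$ such that:
\begin{enumerate}
\item $\varphi_p(s)<\varphi_q(s)$ for all $p\leq r<q$ and all $s\in[0,t]$;
\item $\varphi_i(t)>\varphi_p(t)$ for all $p\leq r$ with $p\neq i$.
\end{enumerate}
\end{Def}

\begin{Rem}\label{Rem: stable}
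A visible pair stays visible if we multiply all functions by one positive continuous function, or reparametrize the interval increasingly. It also stays visible under any perturbation that is small enough on the compact interval $[0,t]$.
\end{Rem}

\begin{Prop}\label{Prop: visible}
For every $n$ there are $n$ real polynomials of degree at most two with at least $(\alpha(n)-7)n$ visible pairs on $[0,\infty)$.
\end{Prop}

\begin{proof}
We may assume that $\alpha(n)\geq8$. Put $k=\alpha(n)-3$ and $N=N(k,1)$. Apply Theorem \ref{Thm: arrays} with $m=1$, $v_1=0$ and $M=1$. We obtain polynomials $f_1,\ldots,f_N$ with at least $(k-1)N$ witnesses. If $(i,1,r)$ is a witness with time $t>1$, then for $p\leq r<q$ and $s\in[0,t]$, condition (W2) gives
\[
f_q(s)-f_p(s)\geq a_{r+1}-a_r-2t-t^2>0.
\]
Together with (W1), this shows that $(i,r)$ is visible.

Stack $\lfloor n/N\rfloor$ vertical translates of this family far apart, and add large constants to reach $n$ polynomials. The visible pairs of each translate stay visible, so there are at least $(k-1)(n-N)$ of them.

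It remains to compare $N$ with $n$. Put $j=k+1\geq6$ and $x=A_j(j)$. Lemma \ref{Lem: size} gives $N\leq x$. Since $j+1<\alpha(n)$,
\[
n>A_{j+1}(j+1)\geq A_j(j+1)=A_{j-1}(x)\geq2^x\geq x^2\geq kN.
\]
Therefore $(k-1)(n-N)\geq(k-2)n=(\alpha(n)-5)n$.
\end{proof}

\begin{Lem}\label{Lem: edges}
Consider one of the following situations.
\begin{enumerate}
\item The family $\cC$ consists of parabolas $y=\varphi_i(t)$, and $L$ is the line $t=0$.
\item The family $\cC$ consists of circles surrounding the origin, with polar equations $y=\varphi_i(t)$, where $y$ is the radius and $t$ the angle. The line $L$ is the horizontal axis, and $T=\pi$.
\end{enumerate}
Then $z(L,\cC)$ is at least the number of visible pairs.
\end{Lem}

\begin{proof}
Let $(i,r)$ be visible at $t$. The point with coordinates $(t,\varphi_i(t))$ lies on no other curve, so it lies on an edge of the $i$-th curve. The region
\[
\Big\{(s,y)\ \Big|\ 0\leq s\leq t,\ \max_{p\leq r}\varphi_p(s)<y<\min_{q>r}\varphi_q(s)\Big\},
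\]
where an empty minimum is $+\infty$, is connected, avoids all the curves and meets $L$. Hence this edge is adjacent to a face of the zone.

Suppose that $(i,r')$ is visible at $t'$, with $r'>r$. Then $\varphi_i-\varphi_{r+1}$ is negative at $t$ and positive at $t'$. The two points of the $i$-th curve lie on opposite sides of the curve $r+1$, and hence on different edges. Thus distinct visible pairs give distinct edges.
\end{proof}

\subsection{Circles and spheres}

\begin{Thm}\label{Thm: circles}
Let $L$ be the horizontal axis. For every $n$ and every $\delta>0$, there is a family $\cC$ of $n$ circles, with centers within $\delta$ of the origin and radii within $\delta$ of $1$, such that
\[
z(L,\cC)\geq(\alpha(n)-7)\,n.
\]
\end{Thm}

\begin{proof}
Take the polynomials of Proposition \ref{Prop: visible}. To $f(t)=a+bt+ct^2$ associate the circle with center $\varepsilon(p,q)$ and radius $1+\varepsilon w$, where
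\[
p=\frac{a-c}2,\qquad q=\frac b2,\qquad w=\frac{a+c}2.
\]
For small $\varepsilon>0$, this circle surrounds the origin, and its polar equation is
\[
R(\theta)=\varepsilon(p\cos\theta+q\sin\theta)+\sqrt{(1+\varepsilon w)^2-\varepsilon^2(p\sin\theta-q\cos\theta)^2}.
\]
As $\varepsilon\to0$, we have, uniformly in $\theta\in[0,\pi)$,
\[
\frac{R(\theta)-1}{\varepsilon}\longrightarrow w+p\cos\theta+q\sin\theta=\frac{f(t)}{1+t^2},\qquad t=\tan\frac\theta2.
\]
By Remark \ref{Rem: stable}, for small $\varepsilon$ every visible pair of the polynomials is a visible pair of the polar equations. This stays true after a small perturbation into general position. Lemma \ref{Lem: edges} concludes the proof.
\end{proof}

\begin{Rem}
An inversion centered at a point outside $L$ and not on any of the circles turns $L$ into a circle. So the same lower bound holds for the zone of a circle in an arrangement of circles.
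\end{Rem}

A \emph{cell} of a family of spheres in $\Rr^d$ is a component of the complement of their union. A \emph{vertex} of a cell is a point of its closure where $d$ of the spheres meet transversally.

\begin{Cor}\label{Cor: spheres}
Fix $d\geq2$. There are $n$ spheres and a hyperplane $H$ in $\Rr^d$ such that the cells meeting $H$ have $\Omega(n^{d-1}\alpha(n))$ vertices in total.
\end{Cor}

\begin{proof}
It suffices to use $(d-1)n$ spheres. Place the $n$ circles of Theorem \ref{Thm: circles} in $\Rr^2\times\{0\}$ and let $H=\{x_2=0\}$. Each vertex belongs to at most four edges, and at most $n$ edges have no vertex. Hence the faces of the planar zone have $\Omega(n\alpha(n))$ vertices.

Take the spheres with the same centers and radii as the circles, and the hyperplanes $x_j=\varepsilon i$ for $3\leq j\leq d$ and $1\leq i\leq n$. These hyperplanes intersect in $n^{d-2}$ planes parallel to $\Rr^2\times\{0\}$. For small $\varepsilon$, the spheres and $H$ cut each such plane in a configuration with the same combinatorics as the original one. Let $F$ be a face of the zone in one of these planes. Moving the points of $F$ slightly in the direction $(0,0,1,\ldots,1)$ takes them into a single cell, which meets $H$ and whose closure contains $F$. This gives $\Omega(n^{d-1}\alpha(n))$ distinct vertices.

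Finally, apply an inversion centered at a point of $H$ that lies on none of the spheres and hyperplanes of the family. It preserves $H$ and turns these hyperplanes into spheres.
\end{proof}

\section{Matching upper bounds}\label{Section: upper}

In this section we show that the examples are optimal for parabolas and for circles of comparable radii. We refine the transcription of a zone into a word from \cite{EGPPSS}, in order to exclude alternations of length five.

\subsection{Pinned families of cross-cuts}

Let $\Delta$ be a closed rectangle and $\infty$ a point of its boundary. Identify $\partial\Delta\setminus\{\infty\}$ with $\Rr$, increasing in the counterclockwise direction. A \emph{cross-cut} is a simple arc $\gamma\subset\Delta\setminus\{\infty\}$ that meets $\partial\Delta$ exactly in its two endpoints. Denote by $I_\gamma\subset\Rr$ the open interval between them.

\begin{Def}
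Let $\cA$ be a family of cross-cuts in general position, any two of which cross at most twice. The family is \emph{pinned} if there are points $x_\gamma\in I_\gamma$, for $\gamma\in\cA$, such that $x_\gamma=x_{\gamma'}$ whenever $\gamma$ and $\gamma'$ cross twice.
\end{Def}

\begin{Lem}\label{Lem: pinned}
A pinned family $\cA$ of $n$ cross-cuts satisfies $\out(\cA)\leq\lambda_3(4n)+2n$.
\end{Lem}

\begin{proof}
The arcs cut the interior of $\Delta$ into \emph{regions}. Adding the arcs one at a time shows that each region is a Jordan domain. The endpoints cut $\partial\Delta$ into $2n$ \emph{gaps}. The unbounded face of $\cA$ consists of the exterior of $\Delta$, the gaps, and the regions having a gap in their boundary. For each such region $F$, choose a point $p_F$ in one of its gaps, distinct from $\infty$ and from all the $x_\gamma$.

For each $\gamma$, its endpoints and $x_\gamma$ cut $\Rr$ into four open intervals. Our letters are the $4n$ pairs $(\gamma,J)$, where $J$ is one of these intervals. Go through the regions $F$ in increasing order of $p_F$, and walk once clockwise around each of them, starting at $p_F$. For each edge of an arc $\gamma$ met on the way, write the letter $(\gamma,J)$ with $p_F\in J$. The resulting word has length $\out(\cA)$. Consecutive edges of a region lie on different arcs unless a gap separates them. Hence we can remove all repetitions of adjacent letters by deleting at most $2n$ letters. It remains to show that two distinct letters $(\gamma,J)$ and $(\gamma',J')$ have no alternation of length five.

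If $J\cap J'$ is empty, all occurrences of one letter precede those of the other. Assume that $J\cap J'$ is not empty, so that $\gamma\neq\gamma'$. This interval contains no endpoint of $\gamma$ or $\gamma'$. It therefore lies on the boundary of a single region $G$ of the family $\{\gamma,\gamma'\}$, and every $F$ with $p_F\in J\cap J'$ is contained in $G$.

The edges of these regions $F$ that lie on $\gamma\cup\gamma'$ are written in their clockwise order along $\partial G$, starting from $J\cap J'$. For the edges of a single region, this holds because the Jordan domains $F\subset G$ induce the same cyclic order on their common boundary points. For two regions with $p_F<p_{F'}$, join $p_F$ and $p_{F'}$ to the edges in question by paths inside $F$ and $F'$. The paths are disjoint, so the edge of $F$ comes first.

If $\gamma$ and $\gamma'$ cross at most once, then $\partial G$ contains at most two edges of the family $\{\gamma,\gamma'\}$. If they cross twice, it contains at most three. The regions with $p_F\in J\cap J'$ thus contribute an alternation of length at most two, respectively three. The regions with $p_F$ to the left of $J\cap J'$ contribute only the letter whose interval extends further to the left, and similarly on the right.

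An alternation of length five therefore requires that $\gamma$ and $\gamma'$ cross twice, and that one interval, say $J'$, extends beyond the other at both ends. Then $J$ is bounded, so $x_\gamma$ is an endpoint of $J$ and lies in $J'$. This is impossible, since $x_\gamma=x_{\gamma'}\notin J'$.
\end{proof}

\begin{Cor}\label{Cor: parabolas}
The maximal complexity of the zone of a vertical line in a family of $n$ parabolas is $\Theta(n\alpha(n))$.
\end{Cor}

\begin{proof}
The lower bound follows from Proposition \ref{Prop: visible}, Remark \ref{Rem: stable} and Lemma \ref{Lem: edges}. For the upper bound, take on each side of the line a rectangle with one side on the line, which contains all vertices on that side and which every parabola traverses from left to right. Put $\infty$ on its bottom side and all the $x_\gamma$ at one point of its top side. The cross-cuts form a pinned family. Every side of an edge of the zone contributes to the unbounded face of one of the two families. Now apply Lemma \ref{Lem: pinned} and Theorem \ref{Thm: HS}.
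\end{proof}

\subsection{Circles of comparable radii}

A \emph{cap} on a horizontal line is a circular arc, shorter than a half circle, that has its endpoints on the line and lies above it. Its \emph{chord} is the open segment between its endpoints.

\begin{Lem}\label{Lem: caps}
Let $q=\lceil1+\log_2\rho\rceil$. A family of caps on one line, in general position and with radii in $[1,\rho]$, can be partitioned into at most $2q$ pinned families.
\end{Lem}

\begin{proof}
Regard the caps as cross-cuts of a large rectangle whose bottom side is on the line, with $\infty$ on its top side. Then $I_\gamma$ is the chord of $\gamma$. We measure positions and lengths along the line.

Suppose that $\gamma$ and $\gamma'$ cross twice. Their chords meet, because each cap lies over its chord. Their endpoints do not interlace, because the number of crossings is even. So the chords are nested, say $I_{\gamma'}\subset I_\gamma$. Let $r,r'$ be the radii and $\theta,\theta'\in(0,\pi/2)$ the angles that the caps make with the line.

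The homothety of positive ratio that takes $I_\gamma$ to $I_{\gamma'}$ has its center in $I_\gamma$. It therefore maps the convex region under $\gamma$ into itself. If $\theta'\leq\theta$, the image of this region contains $\gamma'$, and the caps do not cross. Hence $\theta'>\theta$. Since $|I_\gamma|=2r\sin\theta$ and $|I_{\gamma'}|=2r'\sin\theta'$, we obtain
\begin{equation}\label{Eq: comparable}
|I_{\gamma'}|<|I_\gamma|<\rho\,|I_{\gamma'}|.
\end{equation}

For each cap, let $e_\gamma$ be the integer with $2^{e_\gamma}<|I_\gamma|\leq2^{e_\gamma+1}$, and choose an integer multiple $x_\gamma$ of $2^{e_\gamma}$ in $I_\gamma$. Sort the caps by the residue of $e_\gamma$ modulo $q$ and by the parity of $2^{-e_\gamma}x_\gamma$. Suppose that the caps $\gamma,\gamma'$ above are in the same class. By \eqref{Eq: comparable}, we have $0\leq e_\gamma-e_{\gamma'}<q$, so $e_\gamma=e_{\gamma'}$. The points $x_\gamma$ and $x_{\gamma'}$ then differ by a multiple of $2^{e_\gamma+1}$. Both lie in the open interval $I_\gamma$, of length at most $2^{e_\gamma+1}$, so they are equal. Thus each class is pinned.
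\end{proof}

\begin{Thm}\label{Thm: tight}
Fix $\rho>1$. The maximum of $z(L,\cC)$, over all lines $L$ and all families $\cC$ of $n$ circles with radii in $[1,\rho]$, is $\Theta(n\alpha(n))$. The constant in the upper bound depends only on $\rho$.
\end{Thm}

\begin{proof}
The lower bound follows from Theorem \ref{Thm: circles} after rescaling.

For the upper bound, let $L$ be the line $y=0$. A small vertical translation of the circles does not change $z(L,\cC)$, and puts them in general position with respect to all the lines $y=j$, $j\in\Zz$. These lines cut the plane into strips of height one, and no circle is contained in a strip. For a strip $S$, let $\cA_S$ be the family of arcs in which the circles meet $S$, and let $n_S$ be their number. A circle contributes at most two arcs to a strip and meets at most $2\rho+2$ strips. Hence
\[
n_S\leq2n\qquad\text{and}\qquad\sum_Sn_S\leq(4\rho+4)\,n.
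\]

Consider a side of an edge that is adjacent to a face of the zone, and choose a point of this edge in the interior of a strip $S$. There is a path from this side of the point to $L$ inside the face. It reaches the boundary of $S$ without crossing a circle. So the corresponding side of an edge of $\cA_S$ is adjacent to the unbounded face of $\cA_S$. Distinct sides of edges of $\cC$ give distinct sides in this way, and therefore
\[
z(L,\cC)\leq\sum_S\out(\cA_S).
\]

The arcs of $\cA_S$ that join the two boundary lines of $S$ form a pinned family. To see this, truncate $S$ to a long rectangle, put $\infty$ on its left side, and put all the $x_\gamma$ at one point of its right side. An arc with both endpoints on the lower line has height less than its radius, so it is a cap. By Lemma \ref{Lem: caps}, these arcs form at most $2q$ pinned families. After a reflection, the same holds for the arcs with both endpoints on the upper line.

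Thus $\cA_S$ is the union of at most $4q+1$ pinned families, and $q$ depends only on $\rho$. We apply Lemma \ref{Lem: pinned} to each of them, and Theorem \ref{Thm: combination} at most $4q$ times. With Theorem \ref{Thm: HS}, this gives
\[
\out(\cA_S)=O\big(\lambda_3(4n_S)+n_S\big)=O\big(n_S\,\alpha(n)\big),
\]
with constants depending only on $\rho$. Summing over the strips proves the theorem.
\end{proof}

\end{document}
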